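\documentclass[10pt,a4paper,oneside,reqno]{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\II}{I\!I}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\XX}{\mathcal X}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Hyperbolic three-manifolds fibered by CMC surfaces]{Closed hyperbolic three-manifolds can be fibered by constant mean curvature surfaces}
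\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are closed hyperbolic three-manifolds fibering over the circle so that every fiber has constant mean curvature (CMC). In each genus at least two we obtain infinitely many essentially different monodromies, and the mean curvature of the fibers satisfies $|H|<1/20$. In particular, this answers a question of Hass. The same construction gives global CMC foliations of singly and doubly degenerate manifolds, and of quasi-Fuchsian manifolds that are arbitrarily far from the Fuchsian locus and contain arbitrarily many minimal surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus at least two. The simplest complete hyperbolic metrics on $\Sigma\times\R$ are the \emph{Fuchsian} ones, which contain a closed totally geodesic surface. They deform to \emph{quasi-Fuchsian} metrics, parameterized by two conformal structures at infinity. When these conformal structures diverge one reaches \emph{degenerate} manifolds, among them the infinite cyclic covers of closed hyperbolic manifolds fibering over the circle.

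All these manifolds are topologically foliated by copies of $\Sigma$. In the Fuchsian case the leaves can be chosen of \emph{constant mean curvature} (CMC). This paper shows that this property can persist all the way to the fibered case. Throughout, the mean curvature $H$ is the average of the principal curvatures.

\begin{defi}
A \emph{CMC foliation} of a Riemannian three-manifold $M$ is a diffeomorphism $\Sigma\times\R\to M$ that sends each slice $\Sigma\times\{s\}$ to a surface of constant mean curvature $H(s)$. It is \emph{monotone} if $H'>0$ everywhere. A \emph{CMC fibration} of a closed Riemannian three-manifold is a smooth submersion onto the circle, each fiber of which has constant mean curvature.
\end{defi}

\subsection*{Historical perspective}
Thurston asked to what extent quasi-Fuchsian manifolds admit CMC foliations; see \cite[\S1]{HW13}. Their ends always do, by work of Mazzeo and Pacard \cite{MP} (see also \cite{Quinn}). On the other hand, Huang and Wang \cite{HW13} constructed a quasi-Fuchsian manifold with no global CMC foliation. Choudhury, Mazzoli and Seppi \cite{CMS} obtained monotone CMC foliations on a neighbourhood of the Fuchsian locus, and Huang, Lin and Zhang \cite{HLZ} obtained them by a flow method under a smallness assumption on the minimal surface. Both results go towards Thurston's conjecture that a CMC foliation exists whenever $M$ is \emph{almost-Fuchsian}, that is, contains a closed minimal surface with principal curvatures in $(-1,1)$. A monotone foliation forces the closed minimal surface to be unique, so monotone foliations cannot occur in the cyclic cover of a fibered manifold.

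For fibered manifolds, the problem of finding geometrically distinguished fibers goes back to Uhlenbeck \cite{Uhl} and Anderson \cite{And}, and most of what is known is negative. Obstructions to fibrations by minimal surfaces were found by Hass \cite{Hass}, in work originating from conversations with Thurston, and in \cite{HW19,WW,FVP}. In the positive direction, Guaraco, Lima and Vargas Pallete \cite{GLP} constructed foliations in which each leaf is minimal or has nowhere vanishing mean curvature. The existence of foliations by closed CMC surfaces in further classes of hyperbolic manifolds is raised in the final remarks of \cite{HW19}. Hass \cite[\S5, Question 1]{Hass} asks whether some closed hyperbolic three-manifold has a fibration whose fibers merely satisfy $|H|\leq1$. We know of no earlier example of a CMC fibration of a closed hyperbolic three-manifold.

\subsection*{Main results and outline of the strategy}

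\begin{thmx}\label{thm:fibration}
For every closed oriented surface $\Sigma$ of genus at least two, there are infinitely many pseudo-Anosov mapping classes of $\Sigma$, no two of which have conjugate non-trivial powers, whose hyperbolic mapping tori admit a CMC fibration with fiber $\Sigma$. The mean curvature of the fibers takes both signs and satisfies $|H|<1/20$.
\end{thmx}

The examples are explicit. The surface $\Sigma$ covers the orbifold $\OO=S^2(2,2,2,3)$, whose Teichm\"uller space is the hyperbolic plane $\Hyp^2$ with its usual action of $\SL$. Set
\[
\RR=\{\tau\in\Hyp^2\;:\;\operatorname{Im}(A\tau)\leq 3/2\ \text{ for all }A\in\SL\}.
\]
We construct a CMC fibration for every hyperbolic element of $\SL$ whose axis lies in $\RR$, for instance $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The monodromy is a lift to $\Sigma$ of a power of that element.

More generally, let $\gamma\subset\RR$ be a geodesic segment, ray or line. A finite endpoint of $\gamma$ determines a conformal structure on $\Sigma$. An ideal endpoint is irrational, and determines an ending lamination. Let $M(\gamma)\cong\Sigma\times\R$ be the complete hyperbolic manifold with these end invariants, which is unique by \cite{BCM}. It is quasi-Fuchsian, singly degenerate or doubly degenerate according to whether $\gamma$ is a segment, a ray or a line.

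\begin{thmx}\label{thm:foliation}
For every geodesic segment, ray or line $\gamma\subset\RR$, the manifold $M(\gamma)$ admits a CMC foliation with $|H|<1$. If $M(\gamma)$ is almost-Fuchsian, the foliation is monotone.
\end{thmx}

Since $\RR$ contains uncountably many lines, this covers uncountably many doubly degenerate manifolds. Long segments give the following.

\begin{thmx}\label{thm:far}
For every $\Sigma$ and every $N>0$, there is a quasi-Fuchsian manifold homeomorphic to $\Sigma\times\R$ whose convex core has volume at least $N$, and which admits a CMC foliation with at least $N$ minimal leaves.
\end{thmx}

Thus neither the distance from the Fuchsian locus nor the number of minimal surfaces obstructs the existence of a CMC foliation. All our manifolds cover hyperbolic orbifolds with fiber $\OO$. In particular, Theorem \ref{thm:foliation} verifies Thurston's conjecture only for the almost-Fuchsian manifolds $M(\gamma)$, and we do not settle that conjecture in general.

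The idea is to build the three-manifold from its leaves. The Gauss--Codazzi equations for CMC surfaces homeomorphic to $\OO$ reduce to a mean field equation on a flat torus, with a single Dirac mass. Because $\OO$ has small area, this equation can be solved with explicit bounds by majorizing Fourier coefficients (Section \ref{sec:existence}). The solutions form a five-dimensional manifold $\PP$.

Along a fibration $H$ has critical points, where the Jacobi operator is not invertible. We therefore do not use $H$ as a parameter, and prescribe instead the average normal speed. The resulting linear problem is always uniquely solvable, and its solution is positive even on unstable leaves. This defines a flow on $\PP$ whose complete orbits are complete hyperbolic orbifolds foliated by CMC surfaces (Section \ref{sec:flow}). Along an orbit, the conformal structure moves on a curve of small geodesic curvature in $\Hyp^2$, while the area and the mean curvature obey a perturbed linear saddle equation. In Section \ref{sec:foliations} we deduce that there are orbits following every geodesic in $\RR$, and periodic orbits following the closed ones.

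Several ingredients have earlier sources. Spaces of germs of minimal surfaces were studied by Uhlenbeck \cite{Uhl} and Taubes \cite{Taubes}. The Hamiltonian description of CMC evolution is due to Moncrief \cite{Mon} in Lorentzian geometry; for the hyperbolic setting see \cite{KS,SS}. The use of a torus with one cone point as a fiber goes back to J{\o}rgensen \cite{Jor}. Our guiding picture is that the hyperbolic structures in question are not far from Sol geometry, in the sense of Heusener, Porti and Su\'arez \cite{HPS}, and that Sol is foliated by minimal planes.

\section{Preliminaries}

\subsection{The orbifold and its Teichm\"uller space}\label{sec:orbifold}
Let $T=\R^2/\Z^2$. The quotient $T/\pm1$ is a sphere with four marked points. Let $\OO$ be the orbifold obtained by giving order $3$ to the image of the origin and order $2$ to the other three points. We regard tensors on $\OO$ as even tensors on $T\setminus\{0\}$, and we integrate over $T$. If $z$ is a linear complex coordinate on $T$, an orbifold chart at the origin is given by $z^2=\zeta^3$. In this chart $|z|^{-2/3}|dz|^2$ is a smooth metric and $dz^2=\frac94\zeta\,d\zeta^2$. The holomorphic quadratic differentials on $\OO$ are the multiples of $dz^2$.

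The genus two curve $w^2=x^6+x^3+1$ covers $\OO$. The deck group has order $12$, and is generated by $w\mapsto-w$, $x\mapsto e^{2\pi i/3}x$ and $(x,w)\mapsto(1/x,w/x^3)$. Hence every $\Sigma$ covers $\OO$, and we fix such a covering. Analytic statements on $\OO$ are understood equivariantly on the genus two cover.

The Teichm\"uller space of $\OO$ is the space $\Hyp^2$ of translation-invariant metrics $\sigma$ of area one on $T$. A tangent vector at $\sigma$ is a constant traceless symmetric form $P$, and the norm $|P|^2=\frac12\operatorname{tr}((\sigma^{-1}P)^2)$ has curvature $-1$. Define the \emph{height} of $\sigma$ by
\[
Y(\sigma)^{-1}=\min_{v\in\Z^2\setminus\{0\}}\sigma(v,v).
\]
This is the imaginary part of the representative of $\sigma$ in the standard fundamental domain. So $Y\geq\sqrt3/2$, the function $\log Y$ is $1$-Lipschitz, and $\RR=\{Y\leq3/2\}$.

On the geodesic joining the roots of a real binary quadratic form $F$ of discriminant $D>0$, the supremum of $Y$ is $\sqrt D/(2\inf_{\Z^2\setminus\{0\}}|F|)$. By Markov's theorem \cite[Chapters 1--2]{CF}, the inequality $\sqrt D\leq3\inf|F|$ holds for uncountably many forms up to scale, and for infinitely many inequivalent primitive integral ones. Thus $\RR$ contains uncountably many lines, including infinitely many inequivalent axes of hyperbolic elements of $\SL$.

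\subsection{Curves of small curvature}
Set $\kappa=0.275$ and $d_0=\operatorname{artanh}\kappa$. On the $d_0$-neighbourhood of $\RR$ we have
\begin{equation}\label{eq:margin}
Y\leq\tfrac32e^{d_0}<1.99.
\end{equation}

\begin{lemma}\label{lem:curves}
A curve in $\Hyp^2$ of geodesic curvature at most $\kappa$, parameterized by arclength, is an embedded quasi-geodesic with universal constants. It stays within distance $d_0$ of the geodesic segment, ray or line joining its endpoints.
\end{lemma}

\begin{proof}
The first assertion is classical, since $\kappa<1$. For the second it suffices to treat compact arcs. Suppose the distance to the segment has a maximum $d>0$. At a maximum point, the arc is tangent from inside to a circle of radius $d$ or to a curve at distance $d$ from a line. Hence $\tanh d\leq\kappa$.
\end{proof}

\subsection{The Green function}
Set $\rho=4\pi/3$. Given $\sigma$, let $\Delta$ be its Laplacian and $e_k$ the characters of $T$, so that $-\Delta e_k=4\pi^2|k|^2e_k$. Let $\|\cdot\|$ be the $L^2$ norm and $\delta$ the Dirac mass at the origin. The function
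\[
g=\sum_{k\neq0}\frac{e_k}{3\pi|k|^2}
\]
has mean zero and solves $-\Delta g=\rho(\delta-1)$.

Write $(T,\sigma)$ as $\C/(\Z+\tau\Z)$ with $y=\operatorname{Im}\tau=Y(\sigma)$. Put $z=s+t\tau$, $\xi=e^{2\pi iz}$, $q=e^{2\pi i\tau}$ and $B(t)=t^2-t+1/6$. The classical expression of $g$ in terms of the Jacobi and Dedekind functions is
\begin{equation}\label{eq:green}
e^{-3g}=e^{-2\pi yt^2}\left|\frac{\vartheta_1(z)}{\eta(\tau)}\right|^2
=e^{-2\pi yB(t)}|1-\xi|^2\prod_{j\geq1}|1-q^j\xi|^2|1-q^j\xi^{-1}|^2 .
\end{equation}
Near the origin, $g(x)+\frac13\log\sigma(x,x)$ is analytic in $(x,\sigma)$. Therefore $g_\sigma-g_{\sigma_0}$ depends analytically on $\sigma$ as an element of $L^\infty(T)$. We will need three numerical bounds.

\begin{lemma}\label{lem:green}
Suppose $Y(\sigma)\leq2$ and set $V=1.02\,g$. Then $0\leq\hat g\leq0.213$, and
\[
\|g\|\leq0.347,\qquad \int e^{-2V}\leq1.28,\qquad\int e^{2V}\leq1.61.
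\]
\end{lemma}

\begin{proof}
The values of $|k|^2$ are $|j\tau+l|^2/y$ for $j,l\in\Z$. The non-zero ones are at least $1/2$, so $\hat g\leq2/(3\pi)$. Each upper bound below is a convex function of $y\in[\sqrt3/2,2]$, so it is enough to evaluate it at the endpoints.

For $b\geq\sqrt3/2$ and $x\in\R$, Poisson summation gives
\[
\sum_{l\in\Z}\frac1{((l+x)^2+b^2)^2}\leq\frac\pi{2b^3}\sum_{l\in\Z}(1+2\pi|l|b)e^{-2\pi|l|b}\leq1.06\,\frac\pi{2b^3}.
\]
Hence $9\pi^2\|g\|^2\leq\pi^4y^2/45+1.06\,\pi\zeta(3)/y\leq10.67$, which is the first bound.

Integrating \eqref{eq:green} first in $s$, by Parseval's identity, we obtain
\[
\int e^{-3g}=\frac1{|\eta(\tau)|^2\sqrt{2y}}\leq\frac{e^{\pi y/6}}{\sqrt{2y}}\prod_{j\geq1}(1-e^{-2\pi jy})^{-2}\leq1.43.
\]
We have $2V=3pg$ with $p=0.68$. H\"older's inequality gives $\int e^{-2V}\leq1.43^{p}<1.28$.

For the last bound, $g$ is even, so we integrate over $0\leq t\leq1/2$ and double. There the infinite product in \eqref{eq:green} contributes to $e^{2V}$ a factor at most $\Pi(y)=\prod_{j\geq1}(1-e^{-\pi jy})^{-2p}$. Moreover
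\[
\int_0^1|1-\xi|^{-2p}ds=1+\sum_{j\geq1}c_j^2e^{-4\pi jyt},\qquad c_j=\frac{\Gamma(j+p)}{j!\,\Gamma(p)}\leq\frac{j^{p-1}}{\Gamma(p)}.
\]
Using $B(t)\leq1/6-t/2$ in the terms with $j\geq1$, we find
\[
\int e^{2V}\leq\Pi(y)\Bigg(\int_0^1e^{\pi py(x^2/2-1/6)}dx+\frac{e^{\pi py/3}}{2\pi y}\sum_{j\geq1}\frac{c_j^2}{j+p/4}\Bigg).
\]
The last sum is at most $p^2/(1+p/4)+\Gamma(p)^{-2}\int_{3/2}^\infty x^{2p-3}dx<1.076$. So the right-hand side is at most $1.0026\,(1.2484+0.3558)$ for $y=2$, and at most $1.105\,(1.041+0.367)$ for $y=\sqrt3/2$. Both numbers are less than $1.61$.
\end{proof}

\section{Existence of CMC surfaces}\label{sec:existence}

\subsection{A mean field equation}
For a function $u$ of mean zero on $T$, write
\[
Z_\pm=\int e^{\pm u},\qquad m_\pm=e^{\pm u}/Z_\pm,\qquad\av{\phi}_\pm=\int\phi\,m_\pm .
\]
We will see that the Gauss equation of a CMC surface takes the form
\begin{equation}\label{eq:mf}
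\rho^{-1}\Delta u=m-\delta,\qquad m:=(1-\theta)m_++\theta m_-,
\end{equation}
for a parameter $\theta$. Equivalently, $u=g-g*m$. The linearization of \eqref{eq:mf} is, up to sign, the symmetric operator
\[
\LL\phi=-\rho^{-1}\Delta\phi+(1-\theta)\,m_+(\phi-\av\phi_+)-\theta\,m_-(\phi-\av\phi_-).
\]
It annihilates constants, and we regard it as a map from $W^{2,2}$ to $L^2$ on functions of mean zero. Set $N(\phi)=\rho^{-1}\|\Delta\phi\|$.

We look for solutions in the compact convex set
\[
\KK=\{u\in L^2(T,\R)\;:\;0\leq\hat u(k)\leq\hat V(k)\ \text{ for all }k\}.
\]
Its elements are even and have mean zero. They lie in every $L^p$ with $p<\infty$, by the Hausdorff--Young inequality. Since products correspond to convolutions, $0\leq\widehat{u^j}\leq\widehat{V^j}$ for all $j$. In particular $\int e^{\pm5u/2}\leq\int e^{5V/2}<\infty$, so the maps $u\mapsto m_\pm$ are continuous from $\KK$ to $L^2$.

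\begin{lemma}\label{lem:cube}
Let $Y(\sigma)\leq2$, $\theta\in[0,1/2]$ and $u\in\KK$. Then:
\begin{enumerate}
\item[$i)$] $-0.02\leq\hat m(k)\leq1$ for all $k$;
\item[$ii)$] $1\leq Z_-\leq Z_+\leq1.153$ and $\|m_+-m_-\|\leq0.95$;
\item[$iii)$] $\sup|\phi-\av\phi_\pm|\leq0.48\,N(\phi)$ for all $\phi\in W^{2,2}$;
\item[$iv)$] $\LL$ is invertible and positive, and $\|\LL\phi\|\geq0.62\,N(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=\sinh u$ and $C=\cosh u$. Their Fourier coefficients are non-negative and bounded by those of $\sinh V$ and $\cosh V$. All moments of $V$ are non-negative and the first one vanishes. Comparing power series and using Lemma \ref{lem:green},
\[
\int(e^V-1-V)\leq\frac14\int(e^{2V}-1)\leq0.1525,\qquad
0\leq Z_+-Z_-\leq\frac14\int\sinh2V\leq\frac{0.61}8 .
\]
Together with Jensen's inequality, this proves the bounds on $Z_\pm$. It also shows that $b:=Z_-^{-1}-Z_+^{-1}$ lies in $[0,0.077]$. Since $e^V-1-V\geq0$, for $k\neq0$ we have
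\[
\widehat{e^V}(k)\leq\hat V(k)+0.1525\leq0.37 .
\]
Hence $|\hat m_\pm(k)|\leq0.37$ and $\hat S(k)\leq0.37$. Now
\[
\hat m=\Big(\frac{1-\theta}{Z_+}+\frac\theta{Z_-}\Big)\hat C+\Big(\frac{1-\theta}{Z_+}-\frac\theta{Z_-}\Big)\hat S\geq-\frac b2\,\hat S\geq-0.02,
\]
and $\hat m\leq1$ because $m$ is a probability density. This is $i)$.

Next, $\sum_{k\neq0}\widehat{e^V}(k)^2\leq0.61$, so $\|m_\pm-1\|\leq0.79$. The function $m_+-m_-=(Z_+^{-1}+Z_-^{-1})S-bC$ has mean zero, and each of its Fourier coefficients is a difference of two non-negative numbers. Therefore
\[
\|m_+-m_-\|^2\leq4\int\sinh^2V+0.61\,b^2\leq(1.61+1.28-2)+0.004<0.95^2 ,
\]
which completes $ii)$.

Put $h=-\rho^{-1}\Delta\phi$. Then $\phi-\av\phi_\pm=\sum_{k\neq0}\hat g(k)\hat h(k)(e_k-\hat m_\pm(k))$. By Cauchy--Schwarz this is bounded by $1.37\,\|g\|\,\|h\|$, which gives $iii)$.

Finally, let $\phi$ have mean zero. The function $m_\pm(\phi-\av\phi_\pm)-\phi$ is the mean-zero part of $(m_\pm-1)(\phi-\av\phi_\pm)$, so its norm is at most $0.79\cdot0.48\,N(\phi)$. Thus
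\begin{equation}\label{eq:perturb}
\|\LL\phi-(-\rho^{-1}\Delta+1-2\theta)\phi\|\leq0.38\,N(\phi).
\end{equation}
On the other hand $\|(-\rho^{-1}\Delta+t)\phi\|\geq N(\phi)$ for all $t\geq0$. It follows that $\LL$ is self-adjoint, and that for every $t\geq0$ the operator $\LL+t$ is invertible with $\|(\LL+t)\phi\|\geq0.62\,N(\phi)$. This proves $iv)$.
\end{proof}

\begin{prop}\label{prop:solution}
For $Y(\sigma)\leq2$ and $\theta\in[0,1/2]$, Equation \eqref{eq:mf} has a unique solution $u=u(\sigma,\theta)$ in $\KK$. The function $u-g\in W^{2,2}$ depends analytically and $\SL$-equivariantly on $(\sigma,\theta)$.
\end{prop}

\begin{proof}
The Fourier coefficients of $g-g*m$ are $\hat g\,(1-\hat m)$. By item $i)$ of Lemma \ref{lem:cube}, the continuous map $u\mapsto g-g*m$ preserves $\KK$. Schauder's theorem gives a fixed point.

The difference of two solutions in $\KK$ lies in $W^{2,2}$. It is annihilated by the average of the operators $\LL$ along the segment joining them. This average also satisfies \eqref{eq:perturb}, so it is injective. This proves uniqueness, and hence equivariance.

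In terms of $\varphi=u-g$, the equation reads $\rho^{-1}\Delta\varphi=m-1$. It is analytic in $(\sigma,\theta,\varphi)$, with values in $L^2$. Our solutions $\varphi$ are bounded in $W^{2,2}$, hence precompact in $C^0$. By uniqueness they depend continuously on the parameters in $C^0$, and then in $W^{2,2}$ by the equation. Since $\LL$ is invertible, the implicit function theorem gives analyticity.
\end{proof}

\subsection{Estimates on the solutions}
For $u=u(\sigma,\theta)$, define
\[
G=\log(Z_+Z_-),\qquad\chi=\LL^{-1}(m_+-m_-),\qquad n=\frac1{1-\theta\,\partial_\theta G},
\]
\[
\nu=(n-1)\theta,\qquad f=1-n\theta\,(\chi-\av\chi_+).
\]
The function $f$ will be the normal speed of our foliations. We write $\nabla G$ for the gradient of $G$ in $\sigma\in\Hyp^2$ at fixed $\theta$.

\begin{prop}\label{prop:estimates}
We have $\partial_\theta G=\av\chi_+-\av\chi_->0$, and
\[
|\nabla G|<2\kappa,\qquad n<\frac65,\qquad ne^{G/2}<\frac32,\qquad\nu<\frac1{10},\qquad|f-1|<\frac12 .
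\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:cube}, $N(\chi)\leq0.95/0.62<1.54$. Differentiating \eqref{eq:mf} gives $\partial_\theta u=\chi$, so
\[
0<\int\chi\,\LL\chi=\int\chi\,(m_+-m_-)=\partial_\theta G\leq0.213\cdot1.54\cdot0.95<0.32 .
\]
The bounds on $n$, $ne^{G/2}$ and $\nu$ follow. Moreover $|f-1|\leq0.6\cdot0.48\cdot1.54<1/2$.

Now vary $\sigma$ with unit speed. In suitable orthonormal coordinates the Laplacian varies by $\dot\Delta=\partial_1^2-\partial_2^2$, so $\|\dot\Delta\chi\|\leq\|\Delta\chi\|$. The variation $\dot u$ is bounded, and $\LL\dot u=\rho^{-1}\dot\Delta u$ in the sense of distributions. Testing against $\chi$,
\[
|\dot G|=\left|\int\dot u\,\LL\chi\right|=\rho^{-1}\left|\int u\,\dot\Delta\chi\right|\leq\|V\|\,N(\chi)\leq0.354\cdot1.54<0.55 .\qedhere
\]
\end{proof}

The set $\{Y\leq2\}$ is compact modulo $\SL$. By the implicit function theorem, $u(\sigma,\theta)$ therefore extends analytically and equivariantly to $\theta\in(-\epsilon,1/2+\epsilon)$ for some $\epsilon\in(0,0.01)$. We take $\epsilon$ so small that $\LL$ remains invertible and Proposition \ref{prop:estimates} still holds. Note that $G\geq0$, that $n\geq1$ when $\theta\geq0$, and that $\nu>0$ when $\theta>0$.

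\subsection{The space of CMC surfaces}\label{sec:phase}
Consider quadruples $c=(\sigma,P,a,H)$ with $P\in T_\sigma\Hyp^2$, $a>0$ and $H\in\R$. Set
\[
\theta=1-\frac a2(1-H^2),\qquad\mathcal C=\frac12|P|^2-a\theta e^{-G(\sigma,\theta)} .
\]
Let $\PP$ be the zero set of $\mathcal C$ in the region where $Y(\sigma)<2$ and $-\epsilon<\theta<1/2+\epsilon$. On $\PP$ we have $\theta\geq0$ and $|H|<1$. At its points with $P=0$ we have $\partial_a\mathcal C=e^{-G}$. Hence $\PP$ is an analytic hypersurface, of dimension five, on which $\SL$ acts.

To $c\in\PP$ we associate the fundamental forms
\begin{equation}\label{eq:data}
I=\frac{\pi a}3\,m_+\,\sigma,\qquad\II=HI+\frac\pi3P .
\end{equation}
Our sign convention is that a normal variation of speed $\phi$ gives $\dot I=2\phi\,\II$. The principal curvatures are $H\pm\lambda$ with $\lambda=|P|/(am_+)$. Since $m_+m_-=e^{-G}$, the area form $dA$ of $I$ satisfies
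\begin{equation}\label{eq:densities}
(1-H^2)\,dA=\frac\rho2(1-\theta)\,m_+\,dx,\qquad\lambda^2dA=\frac\rho2\,\theta\,m_-\,dx .
\end{equation}
Away from the origin the curvature form of $I$ is $-\frac12\Delta u\,dx$. So \eqref{eq:mf} is the Gauss equation $K_I=-1+H^2-\lambda^2$. The Codazzi equation holds because $P$ is the real part of a holomorphic quadratic differential. In the chart $\zeta$ the metric $I$ has a positive continuous density, which is smooth by elliptic regularity.

Thus $c$ determines a CMC surface $\OO\times\{0\}$ in a hyperbolic orbifold $\OO\times(-\epsilon',\epsilon')$, unique as a germ. We call this germ the \emph{thickening} of $c$. Up to isotopy, the tensors \eqref{eq:data} depend smoothly on $c$ in orbifold charts. Indeed, the implicit function theorem can equally be applied in H\"older spaces on $\OO$, with the hyperbolic metric as background.

Conversely, let $(I,\II)$ be a CMC solution of the Gauss--Codazzi equations on $\OO$. Its conformal class, Hopf differential, area and mean curvature determine $(\sigma,P,a,H)$ and a function $u$ such that \eqref{eq:data} holds. The Gauss--Bonnet formula gives \eqref{eq:densities}, and hence \eqref{eq:mf}. If $(I,\II)$ is close to a pair coming from $\PP$, then $u=u(\sigma,\theta)$ by local uniqueness. In other words, \emph{every CMC pair close to one in $\PP$ is itself in $\PP$}, up to isotopy.

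\section{The CMC flow}\label{sec:flow}

\subsection{Local foliations}
Under a normal variation of speed $\phi$, the mean curvature varies by $2\dot H=-\Delta_I\phi+2(1-H^2-\lambda^2)\phi$. By \eqref{eq:densities}, this reads
\begin{equation}\label{eq:jacobi}
\frac a2\,m_+\dot H=\LL\phi+(1-\theta)\av\phi_+m_+-\theta\av\phi_-m_- .
\end{equation}

\begin{lemma}\label{lem:local}
In the thickening of $c\in\PP$, the CMC surfaces close to $\OO\times\{0\}$ form a smooth one-parameter family, which foliates a neighbourhood of that surface. If its normal speed at $\OO\times\{0\}$ is normalized to have average one, then this speed is $f$, and
\begin{equation}\label{eq:aH}
\dot a=2Ha,\qquad\dot H=\frac2a\big(1-(1+n)\theta\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal H(h)$ be the mean curvature of the normal graph of a small function $h\in C^{2,\alpha}(\OO)$. Consider the map
\[
C^{2,\alpha}\times\R\to C^{0,\alpha}\times\R,\qquad(h,H')\mapsto(\mathcal H(h)-H',\av h_+).
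\]
Its differential at $(0,H)$ is Fredholm of index zero. An element of the kernel is a solution of \eqref{eq:jacobi} with $\dot H$ constant and $\av\phi_+=0$. Integrating gives $a\dot H/2=-\theta\av\phi_-$, and therefore
\[
\LL\phi=-\theta\av\phi_-(m_+-m_-),\qquad\phi=-\theta\av\phi_-(\chi-\av\chi_+).
\]
Hence $\av\phi_-=\theta\,\partial_\theta G\,\av\phi_-$. Since $\theta\,\partial_\theta G<1$, we conclude that $\phi=0$ and $\dot H=0$. So the differential is invertible, and the inverse function theorem gives the family.

The function $f$ satisfies $\av f_+=1$, $\av f_-=n$ and $\LL f=-n\theta(m_+-m_-)$. So it solves \eqref{eq:jacobi} with the stated value of $\dot H$, and it is the normal speed. Since $f>0$, the family is a local foliation. The equation for $\dot a$ is the first variation of area.
\end{proof}

By Section \ref{sec:phase}, the leaves of this family define a curve in $\PP$. Let $\XX(c)$ be its velocity at $c$, with the above normalization. By the implicit function theorem with parameters, $\XX$ is a smooth $\SL$-invariant vector field on $\PP$. By the uniqueness in Lemma \ref{lem:local}, each local family is an orbit of $\XX$ up to reparameterization.

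\begin{prop}\label{prop:glue}
An orbit $c:\R\to\PP$ of $\XX$ determines a complete hyperbolic orbifold $M_c\cong\OO\times\R$, in which the slice $\OO\times\{s\}$ is the CMC surface $c(s)$. If $c(s+s_0)=A\cdot c(s)$ for some $s_0>0$ and $A\in\SL$, then $A$ induces an isometry of $M_c$ that shifts the slices by $s_0$.
\end{prop}

\begin{proof}
The marked Riemannian orbifolds $(\OO,I(s))$ form a smooth bundle over $\R$. Near any value of $s$, Lemma \ref{lem:local} identifies this bundle with an open subset of a thickening, and so gives it a hyperbolic metric. These metrics agree on overlaps. Indeed the thickening and its local CMC family are unique, and an isometry of $\OO$ isotopic to the identity is the identity. Since $|ds|=1/f<2$ and $s$ is proper, the metric is complete. The last assertion holds because the construction is canonical.
\end{proof}

\subsection{Motion in Teichm\"uller space}
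We call $s\mapsto\sigma(s)$ the \emph{path} of an orbit.

\begin{prop}\label{prop:path}
The vector field $\XX$ is analytic, and $\dot\sigma=2ne^GP/a$. Where $P\neq0$, the path has geodesic curvature less than $\kappa$.
\end{prop}

\begin{proof}
We use the Schl\"afli formula of Rivin and Schlenker \cite{RS}. For a smooth family of hyperbolic metrics on a compact three-manifold with boundary, it states that $2\,d\mathrm{Vol}$ equals the integral over the boundary of $(2\,dH+\frac12\langle dI,\II\rangle_I)\,dA$, computed with the outward normal. For the tensors \eqref{eq:data}, the integral over $T$ is the one-form
\[
\alpha=\frac\pi3\big(2a\,dH+H\,da+\langle P,d\sigma\rangle\big).
\]
Here the last term is the usual pairing between the Hopf differential and the variation of the conformal structure, which is unaffected by isotopies. Thus $d\alpha$ is $\pi/3$ times the restriction to $\PP$ of the symplectic form $d(\langle P,d\sigma\rangle-H\,da)$.

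Let $h$ be a positive function on $\PP$ and $\Phi_t$ the local flow of $h\XX$. Apply the Schl\"afli formula, in a finite cover, to the region between the leaves $c$ and $\Phi_t(c)$ as $c$ varies. It shows that $\Phi_t^*\alpha-\alpha$ is exact. Hence $d(h\,\iota_\XX d\alpha)=0$ for every $h$, which forces $\iota_\XX d\alpha=0$.

It follows that $\XX$ is proportional to the Hamiltonian vector field of $\mathcal C$. On $\PP$, the latter satisfies
\[
\sigma'=P,\qquad\nabla_{\sigma'}P=-a\theta e^{-G}\nabla G=-\tfrac12|P|^2\nabla G,\qquad a'=-\partial_H\mathcal C=a^2He^{-G}/n .
\]
Comparing with \eqref{eq:aH}, the factor of proportionality is $2ne^G/a$ on the dense set $\{H\neq0\}$, hence everywhere. The geodesic curvature is at most $|\nabla G|/2$, which is less than $\kappa$ by Proposition \ref{prop:estimates}.
\end{proof}

\subsection{Area and mean curvature}
We replace $(a,H)$ by the coordinates $x_\pm=a(1\pm H)-1$, which are larger than $-1$. Then
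\begin{equation}\label{eq:x}
2a=2+x_++x_-,\qquad2aH=x_+-x_-,\qquad2a\theta=1-x_+x_- .
\end{equation}
A direct computation from \eqref{eq:aH} gives
\begin{equation}\label{eq:saddle}
\dot x_+=2(x_+-\nu),\qquad\dot x_-=-2(x_--\nu),\qquad\dot\theta=-2nH\theta ,
\end{equation}
where $0\leq\nu<1/10$. By Propositions \ref{prop:estimates} and \ref{prop:path},
\begin{equation}\label{eq:speed}
2\sqrt{2\theta/a}\leq|\dot\sigma|\leq3\sqrt{2\theta/a}.
\end{equation}
In particular a path is either constant or regular, and Lemma \ref{lem:curves} applies to it.

\begin{defi}
An orbit is \emph{admissible} if it is defined for all $s\in\R$ and satisfies $Y(\sigma)\leq1.99$ and $x_\pm\geq0$. Its \emph{endpoints} are the limits $\sigma(\pm\infty)\in\Hyp^2\cup\partial\Hyp^2$.
\end{defi}

On an admissible orbit we have $a\geq1$, $\theta\leq1/2$ and $|\dot\sigma|\leq3/a$.

\begin{lemma}\label{lem:admissible}
Let $c$ be an admissible orbit.
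\begin{enumerate}
\item[$i)$] If $x_+\leq1/10$ for all $s$, then $\sigma(+\infty)\in\partial\Hyp^2$. The end $s\to+\infty$ of $M_c$ is degenerate, with ending lamination $\sigma(+\infty)$.
\item[$ii)$] Otherwise $x_+\to\infty$, $H\to1$ and $\sigma(+\infty)\in\Hyp^2$. The end is convex cocompact, with conformal boundary $\sigma(+\infty)$. If $x_+(s_0)\geq1$, the length of the path after time $s_0$ is at most $4/x_+(s_0)$.
\end{enumerate}
The symmetric statements hold for $x_-$ and $s\to-\infty$. Moreover:
\begin{enumerate}
\item[$iii)$] A sequence of admissible orbits with $\sigma(0)$ and $a(0)$ bounded has a subsequence converging to an admissible orbit, and the endpoints converge as well.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:saddle}, $\limsup_{s\to+\infty}x_-\leq1/10$. In case $i)$, \eqref{eq:x} and \eqref{eq:speed} show that the speed is eventually at least one. So the path converges to an ideal point, which is irrational since $Y$ is bounded. For $s\geq0$, the points $c(s)$ stay in a compact set modulo $\SL$. Hence the shortest curves of $\sigma(s)$ give curves of bounded length on the leaves. They exit the end, and converge projectively to the linear foliation determined by $\sigma(+\infty)$. This foliation is therefore the ending lamination.

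If $x_+$ ever exceeds $1/10$, then it grows exponentially, and $H\to1$. If $x_+(s_0)\geq1$, then $2a\geq x_+(s)\geq0.9\,x_+(s_0)e^{2(s-s_0)}$ for $s\geq s_0$. This gives the bound on the length. Since $m_+$ is uniformly bounded below and $|P|^2\leq a$, we have $\lambda\to0$ uniformly. So the leaves are eventually convex, and the end is convex cocompact. The normal projection from a leaf to the conformal boundary has dilatation $(1+H+\lambda)/(1+H-\lambda)$, which tends to one. This proves $ii)$.

For $iii)$, we have $|\dot a|\leq2a$ and $|\dot\sigma|\leq3$. So on each bounded time interval the orbits stay in a compact subset of $\PP$, and a subsequence converges to an admissible orbit. If the limit is in case $ii)$, the tails of the paths are uniformly short, so the endpoints converge. If it is in case $i)$, they converge because the paths are uniform quasi-geodesics.
\end{proof}

\section{Foliations and fibrations}\label{sec:foliations}

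\subsection{Periodic orbits}

\begin{prop}\label{prop:periodic}
Let $A\in\SL$ be hyperbolic, with axis $\gamma\subset\RR$. Then there is an admissible orbit such that $c(s+s_0)=A\cdot c(s)$ for some $s_0>0$. Along it, $|H|<1/20$.
\end{prop}

\begin{proof}
Let $D$ be the hyperbolic sine of the signed distance to $\gamma$. Then $|\nabla D|^2=1+D^2$, and the Hessian of $D$ is $D$ times the metric. For a unit vector $v$, set $p_\pm=D\pm dD(v)$. Then $1+p_+p_-=dD(v^\perp)^2$. Along a unit speed curve with tangent $v$ and signed curvature $k$,
\begin{equation}\label{eq:p}
p_\pm'=\pm\big(p_\pm+k\,dD(v^\perp)\big).
\end{equation}
Define $d$ by $\frac32e^d=1.99$. By \eqref{eq:margin}, $\kappa\cosh d<\sinh d<1$. Consider the box
\[
\mathcal B=\{(x_+,x_-,p_+,p_-)\;:\;0\leq x_\pm\leq1/2,\ |p_\pm|\leq\sinh d\}.
\]

Let $t$ be the arclength coordinate of the nearest point on $\gamma$, so that $A$ acts by $t\mapsto t+\ell$ with $\ell>0$. On $\mathcal B$ we have $1+p_+p_->0$. So $(t,p_+,p_-)$ determines a point $\sigma$ within distance $d$ of $\gamma$, and a unique unit vector $v$ at $\sigma$ with $dt(v)>0$. By \eqref{eq:x}, $(x_+,x_-)$ determines $a$, $H$ and $\theta\in(0,1/2]$. Taking $P$ to be the positive multiple of $v$ with $\mathcal C=0$, we identify $\R\times\mathcal B$ with a subset of $\PP$. There $\dot t>0$, so the flow can be written as
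\[
\frac{dw}{dt}=F(t,w),\qquad w\in\mathcal B,
\]
with $F$ smooth and $\ell$-periodic in $t$.

By \eqref{eq:saddle}, \eqref{eq:p} and the bounds $0<\nu<1/10$ and $|k\,dD(v^\perp)|\leq\kappa\cosh d$, the field $F$ is transverse to every face of $\mathcal B$. It points outwards on the faces where $x_+$ or $p_+$ is extremal, and inwards on those where $x_-$ or $p_-$ is extremal.

Extend $F$ to $w\in\R^4$ by composing with the nearest point projection to $\mathcal B$. The extension is bounded and Lipschitz; let $\Phi$ be its time $\ell$ map. For each coordinate $w_i$, the component $F_i$ has one strict sign where $w_i$ is at least its maximum on $\mathcal B$, and the opposite strict sign where $w_i$ is at most its minimum. Therefore $\Phi_i(w)-w_i$ has opposite signs on the two corresponding faces. By the Poincar\'e--Miranda theorem, $\Phi$ has a fixed point.

The corresponding solution is periodic. At an extremum of $w_i$ we have $F_i=0$, so this solution stays in $\mathcal B$. It is therefore an admissible orbit with the required periodicity. By Lemma \ref{lem:admissible} it satisfies $x_\pm\leq1/10$, and \eqref{eq:x} gives $|H|<1/20$.
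\end{proof}

\subsection{Proof of Theorem \ref{thm:foliation}}
By Proposition \ref{prop:glue} and Lemma \ref{lem:admissible}, for the first assertion it suffices to find an admissible orbit with the same endpoints as $\gamma$. The manifold $M(\gamma)$ is then the cover of $M_c$ corresponding to $\Sigma$.

\smallskip\noindent\emph{Segments.} Let $\gamma_t$, for $t\in[0,1]$, be a continuous family of subsegments of $\gamma$ such that $\gamma_0$ is a point and $\gamma_1=\gamma$. Let $J$ be the set of those $t$ for which an admissible orbit with the endpoints of $\gamma_t$ exists. The Fuchsian orbit, given by $P=0$ and $x_\pm=e^{\pm2s}$, shows that $0\in J$.

The set $J$ is closed. Indeed, each of the orbits in question has a time at which $H=0$, and we take it as the origin. At that time $a=2(1-\theta)\leq2$, and $\sigma$ is within distance $d_0$ of $\gamma$. So item $iii)$ of Lemma \ref{lem:admissible} applies.

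To see that $J$ is open, let $c$ be an orbit for $t_0\in J$. Let $M_t$ be the quasi-Fuchsian orbifold whose conformal boundary is given by the endpoints of $\gamma_t$, so that $M_{t_0}=M_c$. The differential in the proof of Lemma \ref{lem:local} is invertible. Hence, for $t$ close to $t_0$, the orbifold $M_t$ contains a CMC surface close to the leaf $c(0)$. It defines a point $c_t(0)\in\PP$, whose orbit $c_t$ is close to $c$ on any prescribed interval $[-S,S]$.

Choose $S$ such that $x_+(S)$ is large and $x_-(S)<1$. By \eqref{eq:saddle}, after time $S$ and as long as $c_t$ is defined, $x_+$ grows exponentially, $x_-<1$, $H>0$ and $\theta$ does not increase. By \eqref{eq:speed}, $|\dot\sigma|\leq5x_+^{-1/2}$. So the remaining length of the path is as small as we wish, if $S$ is large. The same holds before time $-S$. The path of $c$ satisfies \eqref{eq:margin}, so that of $c_t$ satisfies $Y\leq1.99$ for $t$ close to $t_0$. Thus $c_t$ stays in a compact subset of $\PP$ on bounded time intervals, and is defined on $\R$.

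If $x_+$ were negative at some time, it would remain negative afterwards. Hence $x_+\geq0$, and similarly $x_-\geq0$, so $c_t$ is admissible. Finally, $M_{c_t}$ and $M_t$ are complete and have the same holonomy, namely that of the thickening of $c_t(0)$. They are therefore isometric as marked orbifolds. By Lemma \ref{lem:admissible}, $t\in J$. We conclude that $J=[0,1]$.

\smallskip\noindent\emph{Rays and lines.} Exhaust $\gamma$ by segments. Fix a point $\sigma_*\in\gamma$, at distance more than $5$ from the finite endpoint if there is one. The paths just constructed pass within distance $d_0$ of $\sigma_*$, and we take such a time as the origin. For long segments, both halves of the path have length more than $4$. By item $ii)$ of Lemma \ref{lem:admissible}, $x_\pm(0)<1$. Item $iii)$ then provides the required orbit.

\smallskip\noindent\emph{Monotonicity.} Suppose that $M(\gamma)$ is almost-Fuchsian. Its closed minimal surface is unique \cite{Uhl}, so $H$ vanishes at exactly one time, say $s=0$. By \eqref{eq:saddle}, $\theta$ is largest there. Since $n<6/5$, Equation \eqref{eq:aH} gives $\dot H>0$ everywhere, provided that $\theta(0)\leq5/11$.

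Suppose instead that $\theta(0)>5/11$. On the minimal leaf we then have
\[
m\geq2\sqrt{\theta(1-\theta)/(Z_+Z_-)}\geq0.86 .
\]
By \eqref{eq:green}, the average of $g$ over the circle $t=1/2$ is $-\pi y/18<-0.15$. At a minimum point $z_0$ of $g$, therefore,
\[
u(z_0)=\int\big(g(z_0)-g(z_0-x)\big)\,m(x)\,dx\leq0.86\,g(z_0)<-0.129 .
\]
By \eqref{eq:densities}, $\lambda^2(z_0)\geq\frac\theta{1-\theta}e^{-2u(z_0)}>\frac56e^{0.258}>1$. This contradicts the almost-Fuchsian condition.\qed

\subsection{Minimal leaves}
It remains to show that $H$ really oscillates. Call a geodesic of $\Hyp^2$ \emph{exceptional} if it joins the endpoints of an admissible orbit with $H\equiv0$.

\begin{prop}\label{prop:exceptional}
There are finitely many exceptional geodesics modulo $\SL$.
\end{prop}

\begin{proof}
Call a minimal pair $(I,\II)$ on $\OO$ a \emph{fold} if it has a positive Jacobi field $\psi$. These are the turning points of Uhlenbeck's solution curves \cite[\S4]{Uhl}. On an orbit with $H\equiv0$, the area is constant and every leaf is a fold, with $\psi=f$. We may assume that such an orbit exists.

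We first show that every $\sigma\in\Hyp^2$ carries a fold, whose area is a well-defined analytic function of $\sigma$. Write $I=e^w\sigma$, and $r=|\II|^2$ for the norm of $T_\sigma\Hyp^2$. The Gauss and Jacobi equations are
\[
\Delta w=2e^w+2re^{-w}-\rho\delta,\qquad\Delta\psi=2(e^w-re^{-w})\psi .
\]
Let $(w,r)$ be a fold, and $(w',r')$ a solution of the first equation with $r'\geq r$. Integrate the difference of the two equations against $\psi$. Strict convexity of the exponential gives $(w',r')=(w,r)$. So each $\sigma$ has at most one fold $(w,r)$.

Folds are the solutions of the Gauss equation at which the lowest eigenvalue of $-\Delta+2(e^w-re^{-w})$ vanishes. The linearization of this system in $(w,r)$ has index zero, and it is injective. Indeed, testing the linearized Gauss equation against $\psi$ gives $\dot r=0$, so $\dot w$ is a multiple of $\psi$. The derivative of the eigenvalue along $\psi$ is a positive multiple of $\int(e^w+re^{-w})\psi^3$, so $\dot w=0$. Hence the set of those $\sigma$ carrying a fold is open, and the fold depends analytically on $\sigma$.

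The universal cover of a fold is a complete stable minimal surface immersed in $\Hyp^3$. By Schoen's estimate \cite{Schoen}, $\lambda\leq C$ for a universal constant $C$. So $-1-C^2\leq K_I\leq-1$, and $I$ is uniformly comparable to the conformal hyperbolic metric. By elliptic estimates, the set of those $\sigma$ carrying a fold is also closed. It is thus all of $\Hyp^2$.

The area of the fold is the $\SL$-invariant analytic function
\[
\mathcal S(\sigma)=\frac{2\pi}3-\int\lambda^2dA<\frac{2\pi}3 .
\]
The set $\R^2\setminus\Z^2$ contains a $\sigma$-disc of radius $\sqrt Y/2$. At its centre, $e^w\leq16/Y$ by the Ahlfors--Schwarz lemma. Since $\lambda e^w$ is the constant $\sqrt r$, we get $\int\lambda^2dA\leq C\sqrt r\leq16C^2/Y$. So $\mathcal S\to2\pi/3$ as $Y\to\infty$. In particular $\mathcal S$ is not constant, and the set $E=\{\mathcal S\leq\max_{Y\leq2}\mathcal S\}$ is compact modulo $\SL$.

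The path of an admissible orbit with $H\equiv0$ is a regular analytic curve contained in a level set of $\mathcal S$ inside $E$. By Lemma \ref{lem:admissible}, it is a bi-infinite quasi-geodesic. A component of a regular level set projects to a simple closed curve in the modular orbifold which avoids the two cone points. Such a curve represents a trivial, elliptic or parabolic element, so its lifts are not bi-infinite quasi-geodesics. The path therefore lies in a critical level set.

An analytic function has finitely many critical values on a compact set \cite{Sou}. Modulo $\SL$, each of the corresponding level sets in $E$ is a finite graph. The path contains an edge of one of these graphs, and is determined by that edge by analyticity. Hence there are finitely many paths modulo $\SL$.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $\gamma\subset\RR$ be the axis of a hyperbolic element $A\in\SL$, and suppose that $\gamma$ is not exceptional. There is $L>0$ with the following property. If the path of an admissible orbit stays within distance $d_0$ of $\gamma$, then $H$ takes both signs along each of its subarcs of length $L$.
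\end{lemma}

\begin{proof}
Otherwise there are such orbits with longer and longer subarcs on which $H$ does not change sign. Put the origin of time at the midpoints of these subarcs, and translate by powers of $A$ so that $\sigma(0)$ stays bounded. By Lemma \ref{lem:admissible}, eventually $x_\pm(0)<1$, and a subsequence converges to an admissible orbit with the endpoints of $\gamma$. Since $|\dot\sigma|\leq3$, the function $H$ does not change sign anywhere on the limit.

On this limit orbit $x_\pm\leq1/10$. So $a$ is bounded, and it is monotone by \eqref{eq:aH}. Shift the origin of time towards $+\infty$, translate by powers of $A$, and take a limit again. We obtain an admissible orbit with the endpoints of $\gamma$ on which $a$ is constant. Then $H\equiv0$, so $\gamma$ is exceptional, a contradiction.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:fibration} and \ref{thm:far}}
By Section \ref{sec:orbifold} and Proposition \ref{prop:exceptional}, the set $\RR$ contains infinitely many inequivalent axes that are not exceptional.

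\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Let $\gamma$ be such an axis, of an element $A$. Propositions \ref{prop:periodic} and \ref{prop:glue} give a complete hyperbolic orbifold $\OO\times\R$ with CMC slices, and an isometry that shifts the slices and induces $A$. The group $\pi_1\OO$ has finitely many subgroups of each index. So a power of this isometry lifts to $\Sigma\times\R$, where it acts freely and cocompactly. The quotient is a closed hyperbolic manifold, and $s$ descends to a CMC fibration of it with fiber $\Sigma$. In particular the monodromy is pseudo-Anosov. We have $|H|<1/20$ by Proposition \ref{prop:periodic}, and $H$ takes both signs by Lemmas \ref{lem:curves} and \ref{lem:signs}.

The covering $\Sigma\to\OO$ embeds $\Hyp^2$ as a Teichm\"uller disc in the Teichm\"uller space of $\Sigma$, and $\gamma$ becomes the axis of the monodromy. Monodromies with conjugate non-trivial powers give the same closed geodesic in the moduli space of $\Sigma$. The Teichm\"uller disc descends to a non-constant algebraic map from a finite cover of the modular curve to this moduli space, and the fibers of that map have bounded cardinality. So each closed geodesic arises from finitely many inequivalent axes $\gamma$. We thus obtain infinitely many monodromies as in the statement.
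\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:far}]
Let $\gamma$ be a non-exceptional axis in $\RR$, with $L$ as in Lemma \ref{lem:signs}. Apply Theorem \ref{thm:foliation} to a subsegment of $\gamma$ of length $\ell$. The path of the resulting orbit has length at least $\ell$ and stays within distance $d_0$ of $\gamma$. So the foliation has at least $\ell/L-1$ minimal leaves.

Closed minimal surfaces lie in the convex core, and hence so does the region between the first and the last minimal leaf. Between these leaves the path has length at least $\ell-2L$, so the elapsed time is at least $(\ell-2L)/3$. The normal speed has average one, so the volume of this region is the time integral of the area of the leaves. That area is bounded below because $a\geq1$. Taking $\ell$ large gives the result.
\end{proof}

\begin{thebibliography}{HPS01}

\bibitem[And83]{And} M.~T. Anderson. Complete minimal hypersurfaces in hyperbolic $n$-manifolds. \emph{Comment. Math. Helv.} 58 (1983).

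\bibitem[BCM12]{BCM} J.~Brock, R.~Canary and Y.~Minsky. The classification of Kleinian surface groups, II: The ending lamination conjecture. \emph{Ann. of Math.} 176 (2012).

\bibitem[CF89]{CF} T.~Cusick and M.~Flahive. \emph{The Markoff and Lagrange spectra}. Amer. Math. Soc., 1989.

\bibitem[CMS22]{CMS} D.~Choudhury, F.~Mazzoli and A.~Seppi. Quasi-Fuchsian manifolds close to the Fuchsian locus are foliated by constant mean curvature surfaces. arXiv:2204.05736.

\bibitem[FV21]{FVP} J.~Farre and F.~Vargas Pallete. Minimal area surfaces and fibered hyperbolic $3$-manifolds. arXiv:2105.02631.

\bibitem[GLV21]{GLP} M.~Guaraco, V.~Lima and F.~Vargas Pallete. Mean curvature flow in homology and foliations of hyperbolic $3$-manifolds. arXiv:2105.07504.

\bibitem[Has15]{Hass} J.~Hass. Minimal and quasi-minimal fibrations of hyperbolic $3$-manifolds. arXiv:1512.04145, revised version.

\bibitem[HLZ23]{HLZ} Z.~Huang, L.~Lin and Z.~Zhang. Modified mean curvature flow and CMC foliation conjecture in almost Fuchsian manifolds. arXiv:2311.04298.

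\bibitem[HPS01]{HPS} M.~Heusener, J.~Porti and E.~Su\'arez. Regenerating singular hyperbolic structures from Sol. \emph{J. Differential Geom.} 59 (2001).

\bibitem[HW13]{HW13} Z.~Huang and B.~Wang. On almost-Fuchsian manifolds. \emph{Trans. Amer. Math. Soc.} 365 (2013).

\bibitem[HW15]{HW19} Z.~Huang and B.~Wang. Complex length of short curves and minimal fibration in hyperbolic $3$-manifolds fibering over the circle. arXiv:1512.03858.

\bibitem[J{\o}r77]{Jor} T.~J{\o}rgensen. Compact $3$-manifolds of constant negative curvature fibering over the circle. \emph{Ann. of Math.} 106 (1977).

\bibitem[KS07]{KS} K.~Krasnov and J.-M. Schlenker. Minimal surfaces and particles in $3$-manifolds. \emph{Geom. Dedicata} 126 (2007).

\bibitem[Mon89]{Mon} V.~Moncrief. Reduction of the Einstein equations in $2+1$ dimensions to a Hamiltonian system over Teichm\"uller space. \emph{J. Math. Phys.} 30 (1989).

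\bibitem[MP11]{MP} R.~Mazzeo and F.~Pacard. Constant curvature foliations in asymptotically hyperbolic spaces. \emph{Rev. Mat. Iberoam.} 27 (2011).

\bibitem[Qui20]{Quinn} K.~Quinn. Asymptotically Poincar\'e surfaces in quasi-Fuchsian manifolds. \emph{Proc. Amer. Math. Soc.} 148 (2020).

\bibitem[RS99]{RS} I.~Rivin and J.-M. Schlenker. The Schl\"afli formula in Einstein manifolds with boundary. \emph{Electron. Res. Announc. Amer. Math. Soc.} 5 (1999).

\bibitem[Sch83]{Schoen} R.~Schoen. Estimates for stable minimal surfaces in three-dimensional manifolds. In \emph{Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, 1983.

\bibitem[SS72]{Sou} J.~Sou\v cek and V.~Sou\v cek. Morse--Sard theorem for real-analytic functions. \emph{Comment. Math. Univ. Carolinae} 13 (1972).

\bibitem[SS14]{SS} C.~Scarinci and J.-M. Schlenker. Symplectic Wick rotations between moduli spaces of $3$-manifolds. arXiv:1411.4772.

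\bibitem[Tau04]{Taubes} C.~H. Taubes. Minimal surfaces in germs of hyperbolic $3$-manifolds. \emph{Geom. Topol. Monogr.} 7 (2004).

\bibitem[Uhl83]{Uhl} K.~Uhlenbeck. Closed minimal surfaces in hyperbolic $3$-manifolds. In \emph{Seminar on minimal submanifolds}, Ann. of Math. Stud. 103, 1983.

\bibitem[WW19]{WW} M.~Wolf and Y.~Wu. Non-existence of geometric minimal foliations in hyperbolic three-manifolds. arXiv:1901.02983.

\end{thebibliography}

\end{document}
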